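# Translating compact sets apart in arbitrary Polish groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-locally compact Polish group contains continuum many disjoint closed sets, each containing a translate of every compact set. This solves Christensen's countable chain condition problem for Haar null sets in all Polish groups. It also shows that the meager and Haar meager sets coincide only in locally compact groups. By a related separation argument we prove the conjecture of Hrušák, Zapletal and Zindulka that, under CH, the Galvin–Mycielski–Solovay theorem holds in a Polish group if and only if the group is locally compact.

## 1. Introduction

### 1.1 Christensen's problem

A Borel subset $A$ of a Polish group $G$ is *Haar null* if some Borel probability measure $\mu$ satisfies $\mu(gAh)=0$ for all $g,h\in G$. The same definition is used for universally measurable sets. A Borel set $A$ is *Haar meager* if there are a nonempty compact metric space $K$ and a continuous $f:K\to G$ such that every $f^{-1}(gAh)$ is meager in $K$ [Da, DRVV]. Subsets of such sets receive the same names. In locally compact groups these notions agree with "Haar measure zero" and "meager" [EN, §3.3].

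Christensen [Ch], working with abelian groups, asked whether every disjoint family of universally measurable non-Haar-null sets is countable. The best previous results known to me are the following.

* Dougherty [Do] gave a negative answer in many abelian groups.
* Solecki [So1] gave a negative answer in every non-locally compact Polish group **with a two-sided invariant metric**. Under the same hypothesis, his construction gives a meager set that is not Haar meager [Da], [EN, §3.3].
* Solecki's separation argument adapts to *strongly non-locally compact* groups. In these groups, for every identity neighbourhood $U$ there is another one, $V$, with $U\not\subseteq FVF$ for all finite $F$. This condition was considered by Solecki [So2]. Malicki [Ma] verified it for many groups and applied it to left Haar null sets.
* Rosendal [Ro] found a non-locally compact Polish group that is not strongly non-locally compact. So this route does not reach all Polish groups.

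We remove all additional hypotheses.

**Theorem A.** *Let $G$ be a Polish group that is not locally compact, and let $U$ be a neighbourhood of $1$. There are a closed set $C\subseteq G$ and a continuous map $\varphi:C\to2^\omega$ such that for every compact $K\subseteq G$ and every $z\in2^\omega$ there is $g\in U$ with*
$$Kg\subseteq\varphi^{-1}(z).$$

Taking inverses gives the version with left translates.

**Corollary B.** *For a Polish group $G$ the following are equivalent.*

1. *$G$ is locally compact.*
2. *Every disjoint family of universally measurable non-Haar-null sets is countable.*
3. *Every disjoint family of Borel non-Haar-meager sets is countable.*
4. *Every meager set is Haar meager.*

*If these fail, $G$ contains continuum many disjoint closed nowhere dense sets that are neither Haar null nor Haar meager.*

### 1.2 The Galvin–Mycielski–Solovay theorem

A set $S\subseteq G$ has *strong measure zero* if for every sequence $(U_n)$ of identity neighbourhoods there are $g_n\in G$ with $S\subseteq\bigcup_n g_nU_n$. Consider the statement

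> **GMS($G$):** a set $S\subseteq G$ has strong measure zero if and only if $SM\ne G$ for every meager $M\subseteq G$.

Galvin, Mycielski and Solovay proved GMS($\mathbb R$). Kysiak and Fremlin independently proved GMS($G$) for all locally compact Polish groups; see [HZi, §3]. Under the Borel conjecture it holds in every Polish group, so a converse needs a set-theoretic hypothesis.

Under CH, it fails for $\mathbb Z^\omega$, by Hrušák, Wohofsky and Zindulka [HWZ]. Hrušák and Zapletal [HZa] extended this to non-locally compact groups that have a two-sided invariant metric or are closed subgroups of $S_\infty$. The conjecture that under CH it fails for every non-locally compact Polish group goes back to that work and is stated as [HZi, Conjecture 3.6].

We prove in ZFC that every such group contains what [HZi] calls an *anti-GMS set*.

**Theorem C.** *Every non-locally compact Polish group $G$ contains a nonempty closed nowhere dense set $Z$ with the following property. For every sequence $(U_n)$ of open identity neighbourhoods there are $g_n\in G$ such that, for all $g\in G$, the set $Z\cap\bigcup_n gg_nU_n$ is dense in $Z$.*

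**Corollary D.** *Assume CH, or just $\operatorname{cov}(\mathcal M)=\mathfrak c$. A Polish group $G$ satisfies GMS($G$) if and only if it is locally compact.*

### 1.3 Method

Our starting point is the coding by translations in Nagy's paper [Na, §5], which has its roots in [So1] and [EV]. Nagy translates the integer interval $[0,n]$ to a position from which both $n$ and a prescribed bit can be read. Doing this in every coordinate moves any compact box in $\mathbb Z^\omega$ to a position that encodes a prescribed $z\in2^\omega$.

In a general group we need a substitute for a single coordinate, and we need an infinite product of translations to converge. Sections 3 and 4 provide these for the groups in which Solecki's covering condition fails even locally. Section 5 treats the remaining groups by localizing Solecki's argument. Section 6 proves Theorem C, using a separation lemma valid in every non-locally compact Polish group.

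## 2. Notation

From now on, $G$ is a Polish group that is not locally compact, except where stated otherwise. Fix a compatible left-invariant metric $d\le1$ and put
$$|g|=d(1,g),\qquad d'(x,y)=|xy^{-1}|,\qquad B(r)=\{g:|g|<r\}.$$
Then $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$, and $d'$ is a compatible right-invariant metric. The open balls about $x$ are $xB(r)$ for $d$ and $B(r)x$ for $d'$. The metric $d+d'$ is complete [BK, Corollary 1.2.2]. We use three standard facts.

* **(F1)** A set that is totally bounded for both $d$ and $d'$ has compact closure.
* **(F2)** No ball $B(r)$ is totally bounded for $d$ or for $d'$. Otherwise, being symmetric, it would be totally bounded for both, and $G$ would be locally compact.
* **(F3)** For compact $K$ and $\varepsilon>0$ there is $\eta>0$ with $xB(\eta)x^{-1}\subseteq B(\varepsilon)$ for all $x\in K$.

Call a set *$r$-bounded* if it is contained in $FB(r)$ for some finite $F$. Call a set or sequence *$r$-separated* if its members have pairwise $d$-distances at least $r$. A set that is not $r$-bounded contains an infinite $r$-separated sequence.

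**Definition.** $G$ is *compressible* if for every $\varepsilon>0$ there is $\rho>0$ such that for every $\eta>0$,
$$B(\rho)\subseteq FB(\eta)F\quad\text{for some finite }F\subseteq B(\varepsilon).$$
We may always decrease $\rho$, and we may take $F$ symmetric.

**Example.** Non-locally compact compressible groups exist. Consider the increasing homeomorphisms of $\mathbb R$ that are the identity near $+\infty$ and, on each bounded interval, consist of finitely many affine pieces with rational coefficients. As identity neighbourhoods take the subgroups $V_n$ fixing $[-n,\infty)$ pointwise.

These subgroups have countable index and define a group topology. If $g_k$ and $g_k^{-1}$ eventually stabilize on each $[-n,\infty)$, their limits are mutually inverse members of the group. So the group is Polish. It is not locally compact, since every $V_n/V_{n+1}$ is infinite. For $m>n$ there is $a\in V_n$ with $a(-n-1)\le-m$, and then $V_{n+1}\subseteq a^{-1}V_ma$. Hence the group is compressible.

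## 3. Coding one bit in a compressible group

An *$\varepsilon$-switch* is a pair $A_0,A_1\subseteq G$ such that

* $d(A_0,A_1)>0$, and
* for every compact $K$ and each $i\in\{0,1\}$ there is $g\in B(\varepsilon)$ with $Kg\subseteq A_i$.

**Proposition 1.** *If $G$ is compressible, it has an $\varepsilon$-switch for every $\varepsilon>0$.*

The proof splits according to whether the following condition holds.

> **(S)** For every $\varepsilon>0$ there is $\rho>0$ such that for every $\eta>0$ there are $a\in B(\varepsilon)$ and a finite $F\subseteq G$ with $aB(\rho)\subseteq B(\eta)F$.

Again, $\rho$ may be decreased. Proposition 1 follows from the next two lemmas.

**Lemma 2.** *If $G$ is compressible and (S) fails, then $G$ has an $\varepsilon$-switch for every $\varepsilon>0$.*

*Proof.* It suffices to treat small $\varepsilon$, so assume that (S) fails at $\varepsilon$. We first find two metrics in which we can move independently.

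Let $\rho\le\varepsilon$ be given by compressibility for $\varepsilon$. By (F2), there are $\delta\in(0,\rho]$ and an infinite $\delta$-separated sequence $(u_i)$ in $B(\rho)$. Apply the failure of (S) to the radius $\delta/100$ and take inverses. We obtain $\eta>0$ such that
$$B(\delta/100)\,a^{-1}\text{ is not $\eta$-bounded for any }a\in B(\varepsilon).\tag{1}$$

By compressibility, after passing to a subsequence we can write $u_i=cw_ia$, with fixed $c,a\in B(\varepsilon)$ and with $w_i\in B(\eta/100)$. By (1), choose $v_i\in B(\delta/100)$ such that $(v_ia^{-1})$ is $\eta$-separated. Define compatible left-invariant metrics
$$d_0(x,y)=\frac{d(x,y)}{\delta},\qquad d_1(x,y)=\frac{d(xa^{-1},ya^{-1})}{\eta}.$$
All $u_i$ and $v_i$ lie in $B(\varepsilon)$, and for $i\ne j$,
$$d_0(u_i,u_j)\ge1,\quad d_1(u_i,u_j)<\tfrac1{50},\qquad d_1(v_i,v_j)\ge1,\quad d_0(v_i,v_j)<\tfrac1{50}.$$

Let $Q_0\subseteq Q_1\subseteq\cdots$ be nonempty finite sets with dense union. For $k=0,1$ put
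$$A_k=\{y:\ \text{for some }n,\ \ d_k(y,Q_n)<\tfrac1{10}\ \text{ and }\ d_{1-k}(y,Q_n)\ge\tfrac13\}.$$

*Separation.* Let $y\in A_0$ and $y'\in A_1$, with witnesses $n$ and $n'$. If $n\le n'$, then $d_0(y,Q_{n'})<1/10$ and $d_0(y',Q_{n'})\ge1/3$, so $d_0(y,y')>1/5$. If $n'\le n$, then similarly $d_1(y,y')>1/5$. In either case $y^{-1}y'$ lies outside a fixed identity neighbourhood. Hence $d(A_0,A_1)>0$.

*Translation.* Let $K$ be compact. Choose $n$ with $d_0(xv_0,Q_n)<1/20$ for all $x\in K$. By left invariance, $d_0(xv_i,Q_n)<1/10$ for all $i$ and all $x\in K$.

If $d_1(xv_i,Q_n)<1/3$ for some $x\in K$, then $v_i$ is within $d_1$-distance $1/3$ of the compact set $K^{-1}Q_n$. That neighbourhood of $K^{-1}Q_n$ is covered by finitely many open $d_1$-balls of radius $1/2$, and each such ball contains at most one $v_i$. Therefore $Kv_i\subseteq A_0$ for all large $i$. Symmetrically, $Ku_i\subseteq A_1$ for all large $i$. ∎

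**Lemma 3.** *If (S) holds, then $G$ has an $\varepsilon$-switch for every $\varepsilon>0$.*

*Proof.* We store the bit in a measure of noncompactness. Put
$$h(y,r)=\inf\{s>0:\ yB(r)\subseteq B(s)F\text{ for some finite }F\}.$$
This function has the following properties.

* **(h1)** $0<h(y,r)\le1$, and $h$ is nondecreasing in $r$.
* **(h2)** $|h(y,r)-h(y',r)|\le d'(y,y')$.
* **(h3)** If $aB(r)\subseteq bB(s)F$ with $F$ finite, then $h(ya,r)\le h(yb,s)$ for all $y$. In particular, $h(ya,r)\le h(y,r+|a|)$.

Only positivity is not immediate from the definition. Suppose $h(y,r)=0$. Given $s>0$, choose $\eta$ with $y^{-1}B(\eta)y\subseteq B(s)$. Then $yB(r)\subseteq B(\eta)F$ for some finite $F$, so $B(r)\subseteq B(s)y^{-1}F$. As $s$ was arbitrary, this contradicts (F2).

Let $\rho\le\varepsilon$ be given by (S) for $\varepsilon/2$. Let $\sigma\le\rho/4$ be given by (S) for $\rho/4$. Put
$$A_0=\{y:h(y,\rho)<2h(y,\sigma/2)\},\qquad A_1=\{y:h(y,\rho/2)>2h(y,\sigma)\}.$$

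*Separation.* If $y\in A_0$, $y'\in A_1$ and $d(y,y')<\sigma/2$, then (h3) gives
$$h(y',\rho/2)\le h(y,\rho)<2h(y,\sigma/2)\le2h(y',\sigma)<h(y',\rho/2),$$
which is absurd. So $d(A_0,A_1)\ge\sigma/2$.

Now let $K$ be nonempty and compact. By (h1) and (h2),
$$m=\min_{x\in K}h(x,\rho/4)>0.$$

*Translation into $A_1$.* By (F3), choose $\eta$ with $xB(\eta)\subseteq B(m/3)x$ for all $x\in K$. Choose $a\in B(\rho/4)$ and a finite $F$ with $aB(\sigma)\subseteq B(\eta)F$. For $x\in K$, (h3) gives
$$h(xa,\sigma)\le h(x,\eta)\le m/3,\qquad h(xa,\rho/2)\ge h(x,\rho/4)\ge m.$$
Thus $Ka\subseteq A_1$.

*Translation into $A_0$.* Recursively choose $\eta_0\ge\eta_1\ge\cdots>0$, elements $a_i\in B(\varepsilon/2)$ and finite sets $F_i$ such that
$$a_iB(\rho)\subseteq B(\eta_i)F_i,\qquad B(\eta_{i+1})\subseteq a_iB(\sigma/2)a_i^{-1}.$$
By (h3), for all $y\in G$,
$$h(ya_i,\rho)\le h(y,\eta_i),\qquad h(y,\eta_{i+1})\le h(ya_i,\sigma/2).\tag{2}$$

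Take a finite $E\subseteq K$ with $K\subseteq B(m/4)E$, and an integer $N>2\,\#E/m$. For $0\le i\le N$ and $x\in K$ put
$$f_i(x)=h(xa_N^{-1},\eta_i).$$
By (h2) and right invariance, each $f_i$ is $1$-Lipschitz for $d'$. The first inequality in (2), with $i=N$ and $y=xa_N^{-1}$, gives $f_N(x)\ge h(x,\rho)\ge m$. Hence
$$1\ge f_0\ge f_1\ge\dots\ge f_N\ge m\quad\text{on }K.$$
It follows that
$$\sum_{i<N}\sum_{x\in E}\bigl(f_i(x)-f_{i+1}(x)\bigr)\le\#E.$$
So for some $i<N$ we have $f_i-f_{i+1}<m/2$ on $E$. This difference is $2$-Lipschitz, so it is less than $m$ on all of $K$. Therefore $f_i<2f_{i+1}$ on $K$.

Put $g=a_N^{-1}a_i\in B(\varepsilon)$. For $x\in K$, (2) gives
$$h(xg,\rho)\le f_i(x)<2f_{i+1}(x)\le2h(xg,\sigma/2).$$
Thus $Kg\subseteq A_0$. ∎

## 4. Proof of Theorem A for compressible groups

Setting smaller and smaller switches in succession gives a $d$-Cauchy sequence of translations. It need not converge, because $d$ need not be complete. We use compressibility to insert corrections that make the translations totally bounded for $d'$ as well.

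**The coding map.** Choose $r_0>0$ with $\{g:|g|\le r_0\}\subseteq U$. Given $r_n$, use Proposition 1 to choose an $(r_n/4)$-switch $(A^n_0,A^n_1)$. Put
$$\delta_n=d(A^n_0,A^n_1),\qquad \gamma_n=\min(r_n/4,\ \delta_n/6).$$
Let $r_{n+1}\le\gamma_n$ be a radius given by compressibility for $\varepsilon=\gamma_n$. Then
$$r_n/4+\gamma_n+r_{n+1}<r_n,\qquad \gamma_n\to0.\tag{3}$$

For each $n$, the closed sets $D^n_i=\{y:d(y,A^n_i)\le\delta_n/3\}$, $i=0,1$, are disjoint. Put
$$C=\bigcap_n(D^n_0\cup D^n_1),$$
and for $y\in C$ let $\varphi(y)(n)=i$ when $y\in D^n_i$. Then $C$ is closed and $\varphi$ is continuous.

Fix a compact set $K$ and $z\in2^\omega$.

**Setting the switches.** Put $P_0=\{1\}$. Given a finite set $P_n$, choose in order:

1. $g_n\in B(r_n/4)$ with $KP_ng_n\subseteq A^n_{z(n)}$;
2. $\eta_n>0$ with $pB(\eta_n)p^{-1}\subseteq B(2^{-n})$ for all $p\in P_ng_n$;
3. a finite symmetric $F_n\subseteq B(\gamma_n)$ with $B(r_{n+1})\subseteq F_nB(\eta_n)F_n$.

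Then put $P_{n+1}=P_ng_nF_n$.

**Choosing the corrections.** Fix $N$. We define $t_n\in B(r_n)$ by downward recursion, starting from $t_N=1$. Given $t_{n+1}\in B(r_{n+1})$, item 3 provides $a_n\in F_n$ with
$$a_nt_{n+1}\in B(\eta_n)F_n.$$
Put $t_n=g_na_nt_{n+1}$, which lies in $B(r_n)$ by (3). Finally, let $w_N=t_0$. The elements $a_n,t_n$ depend on $N$, but $g_n,F_n,P_n$ do not.

For $n<N$ we have $w_N=p\,a_nt_{n+1}$, where $p=g_0a_0\cdots g_{n-1}a_{n-1}g_n\in P_ng_n$. Since $|a_nt_{n+1}|<2\gamma_n$,
$$w_N\in P_ng_nB(2\gamma_n).\tag{4}$$
By the choice of $a_n$ and item 2, we also have
$$w_N\in pB(\eta_n)F_n\subseteq B(2^{-n})P_{n+1}.\tag{5}$$

For each $n$, these inclusions hold for all but finitely many $N$. So $\{w_N:N\in\omega\}$ is totally bounded for both $d$ and $d'$. By (F1), a subsequence of $(w_N)$ converges to some $g\in G$. Since $|g|\le r_0$, we have $g\in U$.

For $x\in K$ and $N>n$, item 1 and (4) give
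$$d(xw_N,A^n_{z(n)})\le2\gamma_n\le\delta_n/3.$$
Passing to the limit, $xg\in D^n_{z(n)}$ for every $n$. Hence $Kg\subseteq\varphi^{-1}(z)$. ∎

## 5. Proof of Theorem A for the remaining groups

Suppose $G$ is not compressible. Then there is $r>0$ such that for every $\rho>0$ there is $\eta>0$ with
$$B(\rho)\not\subseteq FB(\eta)F\quad\text{for every finite }F\subseteq B(4r).\tag{6}$$
Fix $\theta\in(0,r/8]$ with $\{g:|g|\le\theta\}\subseteq U$.

### Step 1: compact subsets of $B(r)$

This step follows the scheme of [So1]. Let $Q_0\subseteq Q_1\subseteq\cdots$ be nonempty finite subsets of $B(2r)$ whose union is dense in $B(2r)$.

For $\rho\le r$ and $\eta$ as in (6), there are $t_m\in B(\rho)$, $m\in\omega$, with
$$d'(Q_mt_m,Q_lt_l)\ge\eta\qquad(l\ne m).\tag{7}$$
Indeed, it suffices to choose $t_m$ recursively outside $Q_m^{-1}B(\eta)\bigcup_{l<m}Q_lt_l$, which (6) allows.

We define $g_s\in G$, $\rho_s>0$ and closed sets $C_s$ for $s\in\omega^{<\omega}$. Start with $g_\emptyset=1$, $\rho_\emptyset=\theta/2$ and $C_\emptyset=G$. Given these objects for a sequence $s$ of length $n$, take $\eta_s>0$ and $t_{s,m}\in B(\rho_s)$ satisfying (7). Put
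$$g_{s^\frown m}=g_st_{s,m},\qquad C_{s^\frown m}=\{y\in C_s:d'(y,Q_mt_{s,m})\le\eta_s/3\}.$$
Choose $\rho_{s^\frown m}\in(0,\rho_s/2]$ so small that $|t|\le2\rho_{s^\frown m}$ implies
$$|qtq^{-1}|\le\eta_s/6\ \text{ for all }q\in Q_mt_{s,m},\qquad |g_{s^\frown m}\,t\,g_{s^\frown m}^{-1}|\le2^{-n}.\tag{8}$$
Whenever $s'$ extends $s$, we have
$$|g_s^{-1}g_{s'}|\le2\rho_s.\tag{9}$$
In particular, $|g_s|\le\theta$ for all $s$.

For fixed $s$, the sets $C_{s^\frown m}$ have pairwise $d'$-distances at least $\eta_s/3$. By induction, $(C_s)_{s\in\omega^n}$ is a discrete family for each $n$: every point of $G$ has a neighbourhood meeting at most one of its members. Hence
$$D=\bigcap_n\bigcup_{s\in\omega^n}C_s$$
is closed. Each $y\in D$ lies in $\bigcap_nC_{b|n}$ for a unique $b\in\omega^\omega$, which depends continuously on $y$. Define the continuous map $\psi:D\to2^\omega$ by $\psi(y)(n)=b(n)\bmod2$.

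**Claim.** *For every compact $L\subseteq B(r)$ and every $z\in2^\omega$ there is $g$ with $|g|\le\theta$ and $Lg\subseteq\psi^{-1}(z)$.*

We choose $b\in\omega^\omega$ recursively. Given $s=b|n$, the set $Lg_s$ is a compact subset of $B(2r)$. So we can take $m=b(n)\equiv z(n)\pmod 2$ large enough that
$$Lg_s\subseteq B(\eta_s/6)Q_m.$$
By (8) and (9), the sequence $(g_{b|n})$ is Cauchy for both $d$ and $d'$. Let $g$ be its limit. Then $|g|\le\theta$.

With $s,m$ as above, write $g=g_{s^\frown m}t$, where $|t|\le2\rho_{s^\frown m}$. For $x\in L$ we have $xg_{s^\frown m}=vq$ with $|v|<\eta_s/6$ and $q\in Q_mt_{s,m}$. By (8),
$$d'(xg,q)=|vqtq^{-1}|\le\eta_s/3.$$
By induction, $xg\in C_{b|n}$ for all $n$. This proves the claim.

### Step 2: arbitrary compact sets

Let $(q_i)$ be a dense sequence in $G$, and put
$$O_i=\{y:\ d(y,q_i)<r/2\ \text{ and }\ d(y,q_j)>r/4\text{ for all }j<i\}.$$
These open sets cover $G$, as one sees by taking the least $i$ with $d(y,q_i)<r/2$.

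Let $C$ be the set of those $y$ for which all the points $q_i^{-1}y$ with $y\in O_i$ belong to $D$ and have the same $\psi$-value. Call that value $\varphi(y)$. The sets
$$R_{ij}=\{y\in q_iD\cap q_jD:\ \psi(q_i^{-1}y)=\psi(q_j^{-1}y)\}$$
are closed, and $G\setminus C=\bigcup_{i,j}\bigl((O_i\cap O_j)\setminus R_{ij}\bigr)$. So $C$ is closed. The map $\varphi$ is continuous, since it equals $\psi(q_i^{-1}\,\cdot\,)$ on $C\cap O_i$.

Given a compact $K$ and $z\in2^\omega$, choose $N$ with $K\subseteq\bigcup_{j\le N}q_jB(r/8)$. The set
$$L=\{q_i^{-1}x:\ i\le N,\ x\in K,\ d(x,q_i)\le3r/4\}$$
is a compact subset of $B(r)$. Take $g$ from the claim, so that $g\in U$ and $|g|\le r/8$.

Suppose $x\in K$ and $xg\in O_i$. Some $j\le N$ satisfies $d(xg,q_j)<r/4$, so $i\le N$. Also $d(x,q_i)<r/2+r/8$. Thus $q_i^{-1}x\in L$, and $q_i^{-1}xg\in\psi^{-1}(z)$. As this holds for every such $i$, we get $xg\in\varphi^{-1}(z)$. This completes the proof of Theorem A. ∎

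### Proof of Corollary B

If $G$ is locally compact, then Haar null means Haar measure zero, and Haar meager means meager [EN, §3.3]. Statements 2–4 follow, since Haar measure is $\sigma$-finite and a Polish space has no uncountable disjoint family of nonmeager Borel sets.

Otherwise, consider the disjoint closed fibres $A_z=\varphi^{-1}(z)$ from Theorem A. Every Borel probability measure $\mu$ gives positive measure to some compact $K$. If $Kg\subseteq A_z$, then $\mu(A_zg^{-1})>0$. So $A_z$ is not Haar null.

If $f:K\to G$ is continuous on a nonempty compact metric space, choose $g$ with $f(K)g\subseteq A_z$. Then $f^{-1}(A_zg^{-1})=K$. So $A_z$ is not Haar meager.

By separability, all but countably many fibres have empty interior, and these are nowhere dense. Thus statements 2–4 all fail. ∎

## 6. Strong measure zero

Solecki and Uspenskij independently proved that a Polish group is compact if, for every identity neighbourhood $V$, it equals $FVF$ for some finite $F$; see [Ro, Theorem 1.1]. Rosendal's example shows that the local version is false. The next lemma shows that it becomes true when $FVF$ is replaced by $FV\cup VF$. Recall that $G$ is not locally compact.

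**Lemma 4.** *For every $\varepsilon>0$ there is $\eta>0$ such that*
$$B(\varepsilon)\not\subseteq FB(\eta)\cup B(\eta)F\quad\text{for every finite }F\subseteq G.$$

*Proof.* Suppose instead that for every $\eta>0$ there is a finite $F_\eta$ with
$$B(\varepsilon)\subseteq F_\eta B(\eta)\cup B(\eta)F_\eta.\tag{10}$$
By (F2), choose $\kappa\in(0,\varepsilon/2)$ and an infinite $10\kappa$-separated sequence $(p_j)$ in $B(\varepsilon/2)$. Put
$$T=\{z\in B(\varepsilon):\ B(\kappa)z\text{ is $\kappa$-bounded}\}.$$

*The set $T$ is $2\kappa$-bounded.* By (10), finitely many sets of the form $B(\kappa/2)fB(\kappa/2)$ cover $T$. If $z,z'$ belong to the same such set, then $z'\in B(\kappa)zB(\kappa)$. So $T$ is covered by finitely many sets $B(\kappa)zB(\kappa)$ with $z\in T$. Each of these is $2\kappa$-bounded by the definition of $T$.

*The set $T$ contains arbitrarily large finite $10\kappa$-separated sets.* Given $N$, choose $\eta\le\kappa$ with $B(\eta)p_i\subseteq p_iB(\kappa)$ for all $i<N$. A $d$-ball of radius $\eta$ meets at most one of the sets $p_jB(\kappa)$. So some $p_jB(\kappa)$ misses $F_\eta B(\eta)$. As $p_jB(\kappa)\subseteq B(\varepsilon)$, (10) gives $p_jB(\kappa)\subseteq B(\eta)F_\eta$. Taking inverses, we get for every $i<N$
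$$B(\kappa)p_j^{-1}p_i\subseteq F_\eta^{-1}B(\eta)p_i\subseteq F_\eta^{-1}p_iB(\kappa).$$
Thus the $N$ points $p_j^{-1}p_i$ lie in $T$. They are $10\kappa$-separated by left invariance.

A ball of radius $2\kappa$ contains at most one point of a $10\kappa$-separated set, so the two conclusions contradict each other. ∎

### Proof of Theorem C

We build a dense union of small open holes, arranged so that finite unions of holes can be translated off themselves.

**Construction.** Fix an enumerated countable base of nonempty open sets. We choose points $c_k,q_k$, numbers $\varepsilon_k,\eta_k>0$ and open sets $H_k$ recursively.

At stage $k$, let $W$ be the first basic set disjoint from $H_0\cup\dots\cup H_{k-1}$. For $k\ge1$ it exists because, by (a) below, $c_0$ lies outside the closures of these holes. Being open, $W$ also misses their closures.

Choose $c_k\in W$ and $\varepsilon_k<2^{-k}$ with $c_kB(3\varepsilon_k)\subseteq W$. Let $\eta_k$ be given by Lemma 4 for $\varepsilon_k$, decreased if necessary so that $(\eta_k)$ is nonincreasing. Since $G$ has no isolated points, we can choose
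$$q_k\in c_kB(\varepsilon_k)\setminus\{c_0,\dots,c_k\}.$$
Let $H_k$ be an open neighbourhood of $q_k$ so small that

* **(a)** $\overline{H_k}\subseteq c_kB(\varepsilon_k)\setminus\{c_0,\dots,c_k\}$;
* **(b)** $q_i^{-1}\overline{H_k}\subseteq B(\eta_k/2)\,q_i^{-1}q_k$ for all $i\le k$.

Every basic set eventually meets a hole, so $\bigcup_kH_k$ is dense and open. No $c_i$ lies in any $\overline{H_k}$. Hence
$$Z=\overline{\{c_k:k\in\omega\}}$$
misses every hole. It is therefore nonempty, closed and nowhere dense.

Every neighbourhood of a point $c_i$ meets infinitely many holes, because their union is dense and $c_i$ is in the closure of none of them. Since $H_j\subseteq c_jB(\varepsilon_j)$ and $\varepsilon_j\to0$, it follows that
$$\text{every open set meeting $Z$ contains some }c_jB(3\varepsilon_j).\tag{11}$$

**Claim.** *For every $j$ and every $\tau>0$ there is $u\in G$ such that, for all $x\in c_jB(\varepsilon_j)$, the set $xB(\tau)\cup xuB(\tau)$ meets $Z\cap c_jB(3\varepsilon_j)$.*

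We may assume $\tau\le\varepsilon_j$. Choose $N\ge j$ with $2^{-N}<\tau/2$, and put $H=\bigcup_{j\le k\le N}\overline{H_k}$. For $j\le i\le k\le N$, condition (b), applied at stages $i$ and $k$, gives
$$\overline{H_i}^{\,-1}\,\overline{H_k}\subseteq B(\eta_i/2)\,q_i^{-1}\overline{H_k}\subseteq B(\eta_j)\,q_i^{-1}q_k.$$
Taking inverses handles the pairs with $i>k$. Hence, for some finite $F$,
$$H^{-1}H\subseteq B(\eta_j)F\cup FB(\eta_j).$$
By the choice of $\eta_j$, there is $u\in B(\varepsilon_j)\setminus H^{-1}H$.

Let $x\in c_jB(\varepsilon_j)$. At least one of $x$ and $xu$ is outside $H$; call it $y$. Since $y\in c_jB(2\varepsilon_j)$, it is also outside $\overline{H_k}$ for all $k<j$. By density, $y$ lies in the closure of $\bigcup_{k>N}H_k$. So $d(y,H_k)<\tau/2$ for some $k>N$. Then
$$d(y,c_k)<\tau/2+\varepsilon_k<\tau,\qquad d(c_j,c_k)<2\varepsilon_j+\tau\le3\varepsilon_j.$$
Thus $c_k\in yB(\tau)\cap Z\cap c_jB(3\varepsilon_j)$, which proves the claim.

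**Conclusion.** Let $(U_n)$ be given, and let $Q\subseteq G$ be countable and dense. Partition $\omega$ into two-element sets indexed by $\omega\times Q$. For the pair $\{n,n'\}$ indexed by $(j,a)$, choose $\tau$ with $B(\tau)\subseteq U_n\cap U_{n'}$. Take $u$ from the claim for $j$ and $\tau$, and put
$$g_n=a,\qquad g_{n'}=au.$$

For any $g\in G$ and any $j$, some $a\in Q$ satisfies $ga\in c_jB(\varepsilon_j)$. The claim, with $x=ga$, shows that $\bigcup_ngg_nU_n$ meets $Z\cap c_jB(3\varepsilon_j)$. By (11), its intersection with $Z$ is dense in $Z$. ∎

### Proof of Corollary D

The locally compact case is the Kysiak–Fremlin theorem. The passage from an anti-GMS set to the failure of GMS is known [HZa, HZi], and we include it for completeness. We use the standard fact that in a nonempty Polish space, fewer than $\operatorname{cov}(\mathcal M)$ dense open sets have nonempty intersection.

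Let $G$ be non-locally compact, and take $Z$ from Theorem C. Enumerate $G$ as $\{x_\alpha:\alpha<\mathfrak c\}$, and enumerate all sequences of positive reals as $\{(\tau^\alpha_n)_n:\alpha<\mathfrak c\}$. Theorem C gives open sets
$$O_\alpha=\bigcup_ng^\alpha_nB(\tau^\alpha_n)$$
such that $O_\alpha\cap xZ$ is dense in $xZ$ for every $x\in G$. Since $\operatorname{cov}(\mathcal M)=\mathfrak c$, we can pick
$$s_\alpha\in x_\alpha Z\cap\bigcap_{\beta\le\alpha}O_\beta.$$
Put $S=\{s_\alpha:\alpha<\mathfrak c\}$. Then $SZ^{-1}=G$, and $Z^{-1}$ is nowhere dense.

It remains to check that $S$ has strong measure zero. Given positive reals $(\tau_n)$, choose $\beta$ with $\tau^\beta_n=\tau_{2n}$ for all $n$. The set $S\setminus O_\beta$ has size less than $\mathfrak c$. For each $s$ in this set,
$$\Bigl\{(a_n)\in G^\omega:\ s\in\bigcup_na_nB(\tau_{2n+1})\Bigr\}$$
is dense and open in $G^\omega$. Choose $(a_n)$ in all these sets. Then
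$$S\subseteq\bigcup_ng^\beta_nB(\tau_{2n})\ \cup\ \bigcup_na_nB(\tau_{2n+1}).$$
So $S$ has strong measure zero, and GMS($G$) fails. ∎
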